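\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\cd}{\mathrm{cd}}
\newcommand{\cor}{\mathrm{cor}}
\newcommand{\res}{\mathrm{res}}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{notn}[subsection]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}

\begin{document}

\title{Random two-dimensional profinite groups are absolute Galois groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

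\begin{abstract}
We prove that the profinite surface group of infinite genus is an absolute Galois group. The same holds almost surely for the quotient of the free profinite group of countable rank by $m$ random elements of its commutator subgroup, and this quotient depends only on $m$. Both results follow from a realisation theorem for generic profinite groups of cohomological dimension two, which says that Hilbert 90 is the only obstruction. We also characterise the Sylow subgroups of the random groups by their cohomology.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Delta$ be a finite group and let $I$ be a torsion $\Delta$-module whose $n$-torsion $I[n]$ is finite for every $n\geq1$. The basic example is $\Delta=1$ and $I=(\Q/\Z)^m$.

\begin{defn}\label{marked}
A {\it marked group} is a profinite group $G$ together with a surjection $G\to\Delta$ and a homomorphism
\[
\iota_G\colon H^2(G,I)\to\Q/\Z
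\]
which vanishes on the image of $H^2(\Delta,I)$. A {\it morphism} of marked groups is a surjection $\phi\colon G\to A$ over $\Delta$ such that $\iota_A=\iota_G\circ\phi^*$. A {\it marked embedding problem} for $G$ consists of two morphisms $\phi$ and $\alpha$ with $A$ and $B$ finite:
\[
\xymatrix{
 & G \ar[d]^-{\phi}\ar@{.>}[ld]_-{\psi}\\
B\ar[r]_-{\alpha} & A.}
\]
A {\it solution} is a morphism $\psi$ with $\alpha\circ\psi=\phi$. We call $G$ {\it generic} if it has countably many open subgroups and all its marked embedding problems have solutions.
\end{defn}

\begin{rem}
When $\Delta=1$ and $I=0$, a generic group is free profinite of countably infinite rank, by Iwasawa's theorem \cite{Iw}. In the basic example a marking is an $m$-tuple of classes in the Schur multiplier of $G$.
\end{rem}

Absolute Galois groups of virtual cohomological dimension at most one are completely understood. Lubotzky and van den Dries \cite{LvD} realised all projective groups, and Haran and Jarden \cite{HJ} all real projective groups. P\'al and Quick \cite{PQ} recently showed that the pro-$2$ groups in this class are recognised, and determined, by their mod $2$ cohomology rings.

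Much less is known in dimension two. The standard examples with a known presentation are assembled from local fields, Laurent series fields and free products. Efrat's elementary type conjecture asserts that all finitely generated maximal pro-$p$ Galois groups are built in this way, see the survey \cite{Ef}. One family of a different kind is classical. Labute \cite{La} classified the Demushkin groups of countably infinite rank, and Min\'a\v c and Ware \cite{MW1,MW2} studied which of them are Galois groups; see \cite{BN} for larger ranks. These are pro-$p$ groups with a single relation.

The purpose of this paper is to solve the realisation problem, over fields containing $\Qb$, for all generic groups. Here there is no restriction to one prime or to one relation. Our main result is the following.

\begin{thm}\label{main}
For every pair $(\Delta,I)$ there is a generic marked group $D(I)$, unique up to isomorphism. It has cohomological dimension at most two, and $H^2(D(I),M)$ is dual to $\Hom_{D(I)}(M,I)$ for every finite $D(I)$-module $M$. Moreover the following are equivalent:
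\begin{enumerate}
\item[$(i)$] $D(I)$ is the absolute Galois group of a field containing $\Qb$.
\item[$(ii)$] Every open subgroup of $D(I)$ has torsion-free abelianisation.
\item[$(iii)$] The group $I^{\Delta'}$ is divisible for every subgroup $\Delta'\subseteq\Delta$.
\end{enumerate}
\end{thm}

Condition $(ii)$ is the formal version of Hilbert 90 for the trivial cyclotomic character, studied in \cite{Wu} and \cite{DF}. If $I=\Lambda\otimes\Q/\Z$ for a lattice $\Lambda$, then $(iii)$ says that $\Lambda$ is coflasque in the sense of \cite{CS}.

Write $D_m$ for the generic group of the basic example. Let $F$ be the free profinite group on a countably infinite set converging to $1$, and let $F'$ be its closed commutator subgroup. For $r=(r_1,\ldots,r_m)\in(F')^m$ let $G_r$ be the quotient of $F$ by the closed normal subgroup generated by the $r_j$. The next theorem explains the word generic.

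\begin{thm}\label{presentation}
The following hold:
\begin{enumerate}
\item[$(i)$] $D_1$ has the profinite presentation
$\big\langle x_1,y_1,x_2,y_2,\ldots\ \big|\ \prod_{i=1}^{\infty}[x_i,y_i]\big\rangle$.
\item[$(ii)$] For every $m\geq1$ we have $G_r\cong D_m$ for almost all $r\in(F')^m$ with respect to the Haar measure.
\end{enumerate}
In particular the profinite surface group of infinite genus, and almost all the groups $G_r$, are absolute Galois groups.
\end{thm}

For pro-$p$ groups we obtain a two-dimensional counterpart of the theorem of P\'al and Quick.

\begin{thm}\label{prop}
Let $m\geq1$ and let $G$ be a pro-$p$ group. Then the following are equivalent:
\begin{enumerate}
\item[$(i)$] $G$ is isomorphic to the maximal pro-$p$ quotient of $D_m$.
\item[$(ii)$] $G$ is isomorphic to a Sylow $p$-subgroup of $D_m$.
\item[$(iii)$] $H^1(G,\Q/\Z)$ is divisible, $H^1(G,\F_p)$ has countably infinite dimension, $H^2(G,\F_p)$ has dimension $m$, and the cup product has the following property:
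\begin{enumerate}
\item[$(*)$] for all linearly independent $a_1,\ldots,a_n\in H^1(G,\F_p)$ and all $\beta_1,\ldots,\beta_n\in H^2(G,\F_p)$ there is an $x\in H^1(G,\F_p)$ with $a_i\cup x=\beta_i$ for every $i$.
\end{enumerate}
\end{enumerate}
In particular every pro-$p$ group satisfying $(iii)$ is an absolute Galois group.
\end{thm}

The case $m=1$ of Theorem \ref{prop} concerns one of Labute's groups. For $m\geq2$ the groups cannot be produced by the usual operations.

\begin{corollary}\label{new}
For every prime $p$ and every $m\geq2$ there is a pro-$p$ absolute Galois group with exactly $m$ relations such that:
\begin{enumerate}
\item[$(i)$] all its finitely generated closed subgroups are free;
\item[$(ii)$] it is not a free pro-$p$ product of two non-trivial groups;
\item[$(iii)$] it is not a semidirect product of a non-trivial free abelian pro-$p$ group by a non-trivial group acting by scalars.
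\end{enumerate}
\end{corollary}

Thus in the elementary type conjecture, finitely many generators cannot be replaced by finitely many relations, even if Demushkin groups of infinite rank are added to the building blocks.

Several of our ideas have precedents. Existence and uniqueness of $D(I)$ is an instance of Fra\"iss\'e's method. Finite groups marked by a homology class classify the finite quotients of surface groups stably, by Livingston \cite{Li} and Dunfield--Thurston \cite{DT}, and are used for $3$-manifolds by Sawin--Wood \cite{SW}. Random profinite presentations are studied by Liu--Wood \cite{LW}. Towers of generic function fields are familiar from Merkurjev's work \cite{Me}. Chipchakov \cite{Ch} used such towers to construct quasilocal fields with prescribed divisible Brauer group; to our knowledge the absolute Galois groups of those fields have not been identified. Our Proposition \ref{step} is a relative version of the injectivity of $H^2(B,\Q/\Z)$ in the Brauer group of a field of invariants, which goes back to Saltman \cite{Sa}.

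We do not characterise all absolute Galois groups of dimension two. Our method says nothing about surface groups of finite genus or about dimensions greater than two.

\subsection*{Content}
In Section \ref{sec:marked} we construct the generic groups, and in Section \ref{sec:duality} we compute their cohomology. Section \ref{sec:fields} contains the construction of the fields. In Section \ref{sec:relations} we show that the surface relation and random relations define generic groups. In Section \ref{sec:proofs} we treat pro-$p$ groups and deduce the results stated above. Homomorphisms of profinite groups are continuous and modules are discrete. We use standard facts on the cohomology of profinite groups and fields from \cite{NSW} and \cite{Se}.

\section{A primer on marked groups}\label{sec:marked}

The goal of this section is to prove Proposition \ref{fraisse}. We regard $\Delta$ as a marked group with the zero marking. If $G$ is marked and $A$ is a quotient of $G$ through which $G\to\Delta$ factors, then $A$ has a unique marking for which $G\to A$ is a morphism.

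\begin{rem}\label{countable}
For a finite group $A$ over $\Delta$ the group $H^2(A,I)$ is finite. Indeed, it is killed by $|A|$, and its $p$-primary part is cofinitely generated over $\Z_p$ because that of $I$ is. Hence there are only countably many finite marked groups up to isomorphism. So a marked group with countably many open subgroups has countably many marked embedding problems.
\end{rem}

\begin{lemma}\label{glue}
Let $u\colon X\to W$ and $v\colon Y\to W$ be homomorphisms of abelian groups. Let $\lambda\colon X\to\Q/\Z$ and $\lambda'\colon Y\to\Q/\Z$ be homomorphisms such that $u(x)=v(y)$ implies $\lambda(x)=\lambda'(y)$. Then there is a homomorphism $\nu\colon W\to\Q/\Z$ with $\nu u=\lambda$ and $\nu v=\lambda'$.
\end{lemma}
\begin{proof}
By assumption $u(x)+v(y)\mapsto\lambda(x)+\lambda'(y)$ is well defined on $u(X)+v(Y)$. It extends to $W$ since $\Q/\Z$ is divisible.
\end{proof}

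\begin{lemma}\label{amalgam}
Let $B_1\to A$ and $B_2\to A$ be morphisms of finite marked groups. Then $P=B_1\times_AB_2$ has a marking for which both projections are morphisms.
\end{lemma}
\begin{proof}
Suppose that $c_1\in H^2(B_1,I)$ and $c_2\in H^2(B_2,I)$ have the same inflation to $P$. By Lemma \ref{glue} it suffices to find a class in $H^2(A,I)$ which inflates to both.

Let $E_i$ be an extension of $B_i$ by $I$ with class $c_i$, and let $E$ be an extension of $P$ by $I$ representing the common inflation. There are surjections $E\to E_i$ which cover the projections and are the identity on $I$. The kernel $N_i$ of $E\to E_i$ maps isomorphically onto the kernel of $P\to B_i$. The latter two kernels intersect trivially and generate the kernel of $P\to A$. Hence the normal subgroup $N_1N_2$ maps isomorphically onto the kernel of $P\to A$. So $E/N_1N_2$ is an extension of $A$ by $I$, and its class inflates to $c_1$ and to $c_2$.
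\end{proof}

\begin{prop}\label{fraisse}
There is a generic marked group, and it is unique up to isomorphism.
\end{prop}
\begin{proof}
We construct morphisms of finite marked groups $\Delta=A_0\leftarrow A_1\leftarrow\cdots$. At step $n$ we take a marked embedding problem $(A_i\to A,\ B\to A)$ with $i\leq n$ and put $A_{n+1}=A_n\times_AB$, marked as in Lemma \ref{amalgam}. By Remark \ref{countable} we can arrange that every problem for every $A_i$ is taken at some step. The limit $G$ of the $A_n$ is marked, because $H^2(G,I)$ is the colimit of the groups $H^2(A_n,I)$. Every morphism from $G$ to a finite marked group factors through some $A_i$. Hence $G$ is generic.

Now let $G$ and $G'$ be generic. Enumerate their open normal subgroups as $N_1,N_2,\ldots$ and $N'_1,N'_2,\ldots$. Suppose that we have morphisms $\phi\colon G\to A$ and $\phi'\colon G'\to A$ with $A$ finite; we start with $A=\Delta$. Put $B=G/(N_n\cap\ker\phi)$. Since $G'$ is generic, $\phi'$ lifts to a morphism $G'\to B$. Repeat this with $G$ and $G'$ exchanged, using $N_n'$, and then pass from $n$ to $n+1$. We get an inverse system of finite marked groups whose limit is isomorphic both to $G$ and to $G'$.
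\end{proof}

\section{Duality for generic groups}\label{sec:duality}

In this section $G$ is a generic marked group. For an open subgroup $U\subseteq G$ we put $\iota_U=\iota_G\circ\cor_U^G$, which is defined on $H^2(U,I)$.

\begin{lemma}\label{freedom}
Let $\phi\colon G\to A$ be a morphism with $A$ finite, and let $\alpha\colon B\to A$ be a surjection of finite groups.
\begin{enumerate}
\item[$(a)$] If $\iota_A$ vanishes on the kernel of $\alpha^*\colon H^2(A,I)\to H^2(B,I)$, then $\phi$ lifts to a surjection $G\to B$.
\item[$(b)$] If $\alpha$ has a section and $c\in H^2(B,I)$ is not in the image of $\alpha^*$, then $\phi$ lifts to a surjection $\psi\colon G\to B$ with $\iota_G(\psi^*c)\neq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case $(a)$ the map $\iota_A$ extends to a marking of $B$, and we apply genericity. In case $(b)$ the map $\alpha^*$ is injective, so again there is an extension $\iota_B$. We may add to it any character of the cokernel of $\alpha^*$, so we can arrange that $\iota_B(c)\neq0$.
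\end{proof}

\begin{thm}\label{duality}
Let $U\subseteq G$ be an open subgroup and let $M$ be a finite $U$-module.
\begin{enumerate}
\item[$(a)$] The map $(f,x)\mapsto\iota_U(f_*x)$ is a perfect pairing of finite groups
\[
\Hom_U(M,I)\times H^2(U,M)\to\Q/\Z.
\]
\item[$(b)$] For every non-zero $a\in H^1(U,\Hom(M,I))$ there is an $x\in H^1(U,M)$ with $\iota_U(a\cup x)\neq0$.
\item[$(c)$] We have $\cd(G)\leq2$.
\end{enumerate}
\end{thm}
\begin{proof}
By Shapiro's lemma we may assume that $U=G$. Below $\phi\colon G\to A$ is a morphism to a finite group through which the action on $M$ factors, and which is so large that the given cohomology class is inflated from $A$.

We first prove $(a)$. Let $x=\phi^*x_A\in H^2(G,M)$ pair to zero with every $f$. Let $\alpha\colon B\to A$ be the extension of $A$ by $M$ with class $x_A$. By the five-term exact sequence the kernel of $\alpha^*$ on $H^2(A,I)$ consists of the classes $f_*x_A$ with $f\in\Hom_A(M,I)$. So $\phi$ lifts to $B$ by Lemma \ref{freedom}$(a)$, and therefore $x=0$.

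Now let $f\in\Hom_G(M,I)$ be non-zero and choose $u\in M$ with $f(u)\neq0$. Let $n$ be the exponent of $M$, let $V$ be the free $\Z/n[A]$-module with basis $e_1,e_2$, and put $B=V\rtimes A$. Let $\chi_i\colon V\to\Z/n$ give the coefficient of $e_i$ in the $\Z/n$-basis $\{ge_1,ge_2\mid g\in A\}$. Put
\[
y=\cor_V^B\big(u\cdot(\chi_1\cup\chi_2)\big)\in H^2(B,M).
\]
The restriction of $f_*y$ to $V$ is represented by the bilinear cocycle
\[
(v,w)\mapsto\sum_{g\in A}\chi_1(g^{-1}v)\,\chi_2(g^{-1}w)\,gf(u).
\]
It takes the value $f(u)$ on $(e_1,e_2)$ and the value $0$ on $(e_2,e_1)$. Since coboundaries on $V$ are symmetric, this restriction is non-zero. Hence $f_*y$ is not inflated from $A$, and Lemma \ref{freedom}$(b)$ gives a $\psi$ with $\iota_G(f_*\psi^*y)\neq0$. So the pairing is non-degenerate on both sides. As $\Hom(M,I)$ is finite, $(a)$ follows.

For $(b)$, represent $a$ by a cocycle on $A$, also denoted by $a$. Put $B=M\rtimes A$ and let $y\colon B\to M$ be the cocycle $y(ug)=u$ for $u\in M$, $g\in A$. The class $a\cup y\in H^2(B,I)$ is represented by
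\[
c(ug,u'g')=a(g)(g\cdot u').
\]
By Lemma \ref{freedom}$(b)$ it is enough to show that this class is not inflated from $A$. Since $c$ vanishes on the subgroup $A$, the class could only be inflated if it were zero. So suppose that $c=dh$ for a cochain $h\colon B\to I$. As $c$ vanishes on $M\times M$, the restriction $f=h|_M$ is a homomorphism. For $g\in A$ and $u\in M$ the pairs $(g,u)$ and $(g\cdot u,g)$ have the same product in $B$, and hence
\[
a(g)(g\cdot u)=c(g,u)-c(g\cdot u,g)=g\cdot f(u)-f(g\cdot u).
\]
Thus $a$ is the coboundary of $f$, a contradiction.

Finally, $(a)$ shows that $H^2(G,-)$ carries surjections of finite modules to surjections. Hence $H^3(G,-)$ carries injections of finite modules to injections. Every class in $H^3(G,M)$ dies in a finite coinduced module containing $M$. So $H^3(G,M)=0$, which proves $(c)$.
\end{proof}

\begin{corollary}\label{subgroups}
For every open subgroup $U\subseteq G$ and every prime $p$ the group $H^1(U,\F_p)$ is infinite. Every finitely generated closed subgroup $H\subseteq G$ has cohomological dimension at most one.
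\end{corollary}
\begin{proof}
By Lemma \ref{freedom}$(a)$ the group $G$ surjects onto $\Delta\times(\Z/p)^n$ for every $n$. So $H^1(G,\F_p)$ is infinite. Restriction to $U$ has finite kernel, which gives the first claim.

If $H$ had index prime to $p$ in some open subgroup $U$, then $H^1(U,\F_p)$ would inject into the finite group $H^1(H,\F_p)$. Hence $p^\infty$ divides the index of $H$ in $G$ for every $p$. Let $M$ be a finite $H$-module. The module structure and any given class in $H^2(H,M)$ extend to an open subgroup $U\supseteq H$; call the extended class $x$. Since $\Hom(M,I)$ is finite, we may shrink $U$ so that $\Hom_{U'}(M,I)=\Hom_U(M,I)$ for all open $U'$ with $H\subseteq U'\subseteq U$. Choose such a $U'$ whose index in $U$ kills $M$. Then
\[
\iota_{U'}(f_*\res\,x)=[U:U']\,\iota_U(f_*x)=0
\]
for all $f\in\Hom_{U'}(M,I)$. By Theorem \ref{duality}$(a)$ the class $x$ vanishes on $U'$, and hence on $H$.
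\end{proof}

\section{Generic groups as absolute Galois groups}\label{sec:fields}

The purpose of this section is to prove Theorem \ref{realise}. Throughout the section we assume that $I^{\Delta'}$ is divisible for every subgroup $\Delta'\subseteq\Delta$. In particular $I$ is divisible.

\begin{notn}\label{lattice}
Let $\Lambda=\bigoplus_p\varprojlim_nI[p^n]$ be the direct sum of the Tate modules of $I$, regarded as a discrete $\Delta$-module. It is torsion-free, hence flat over $\Z$, and $\Lambda\otimes\Q/\Z=I$; all tensor products are over $\Z$. We identify $\Q/\Z$ with the group $\mu$ of roots of unity in $\Qb$. For a field $L\supseteq\Qb$ we put $T(L)=\Lambda\otimes L^\times$, so that $I\subseteq T(L)$.
\end{notn}

\begin{lemma}\label{coflasque}
For every finite group $C$ acting on $\Lambda$ through a homomorphism $C\to\Delta$ we have $H^1(C,\Lambda)=0$.
\end{lemma}
\begin{proof}
The sequence $0\to\Lambda\to\Lambda\otimes\Q\to I\to0$ shows that $H^1(C,\Lambda)$ is a quotient of the divisible group $I^C$. It is also killed by $|C|$.
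\end{proof}

\begin{defn}
A {\it marked field} is a countable field $K\supseteq\Qb$ together with the structure of a marked group on its absolute Galois group $G_K$.
\end{defn}

Let $K$ be a marked field with algebraic closure $\overline K$. The quotient $T(\overline K)/I$ is a $\Q$-vector space, so $H^2(G_K,I)=H^2(G_K,T(\overline K))$. Let $L/K$ be a finite Galois extension such that $G_K\to\Delta$ factors through $\Gal(L/K)$. By flatness $H^i(G_L,T(\overline K))=\Lambda\otimes H^i(G_L,\overline K{}^\times)$. Hence Hilbert 90 and the inflation-restriction sequence give a natural exact sequence
\begin{equation}\label{infres}
0\to H^2(\Gal(L/K),T(L))\to H^2(G_K,I)\to\Lambda\otimes\Br(L).
\end{equation}

The next proposition is the key step. It says that a marked embedding problem can be solved over a regular extension without creating unexpected relations in degree two.

\begin{prop}\label{step}
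Let $K$ be a marked field and let $(\phi\colon G_K\to A,\ \alpha\colon B\to A)$ be a marked embedding problem. Then there is a marked field $K'\supseteq K$ such that the restriction map $\rho\colon G_{K'}\to G_K$ is a morphism and $(\phi\circ\rho,\alpha)$ has a solution.
\end{prop}
\begin{proof}
Let $L$ be the fixed field of $\ker\phi$, so that $\Gal(L/K)=A$. Let $L'=L(t_b\mid b\in B)$ be a rational function field. The group $B$ acts faithfully on $L'$, through $\alpha$ on $L$ and by left translation on the variables. Put $K'=(L')^B$ and let $\psi\colon G_{K'}\to\Gal(L'/K')=B$ be the quotient map. As $L$ is algebraically closed in $L'$ and $L\cap K'=K$, the field $K$ is algebraically closed in $K'$. So $\rho$ is surjective, and clearly $\alpha\circ\psi=\phi\circ\rho$.

We need a marking of $G_{K'}$ for which $\rho$ and $\psi$ are morphisms. By Lemma \ref{glue} it is enough to prove the following claim: {\it if $\xi\in H^2(G_K,I)$ and $c\in H^2(B,I)$ satisfy $\rho^*\xi=\psi^*c$, then there is a $c_0\in H^2(A,I)$ with $\phi^*c_0=\xi$ and $\alpha^*c_0=c$.} Indeed, both markings then take the value $\iota_A(c_0)$.

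The class $\psi^*c$ vanishes over $L'$. The map $\Br(L)\to\Br(L')$ is injective because $L'/L$ is purely transcendental, and it stays injective after tensoring with $\Lambda$. So by \eqref{infres} we may regard $\xi$ as an element of $H^2(A,T(L))$. By \eqref{infres} for $L'/K'$, the classes $\alpha^*\xi$ and $c$ have the same image in $H^2(B,T(L'))$.

The group $P=L'^\times/L^\times$ is free abelian on the height one primes of the ring $L[t_b\mid b\in B]$, and $B$ permutes this basis. By Shapiro's lemma $H^1(B,\Lambda\otimes P)$ is a direct sum of groups $H^1(C,\Lambda)$ for subgroups $C\subseteq B$. It vanishes by Lemma \ref{coflasque}. Hence $H^2(B,T(L))\to H^2(B,T(L'))$ is injective, and we obtain
\[
\alpha^*\xi=j(c)\quad\text{in }H^2(B,T(L)),
\]
where $j$ is induced by the inclusion $I\subseteq T(L)$.

Now put $Q=T(L)/I=\Lambda\otimes(L^\times/\mu)$. This group is torsion-free, and the finite group $\ker\alpha$ acts trivially on it. So $H^1(\ker\alpha,Q)=0$. Therefore, in the commutative diagram with exact rows
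\[
\xymatrix{
H^1(A,Q)\ar[r]^-{\partial}\ar[d] & H^2(A,I)\ar[r]^-{j}\ar[d]^{\alpha^*} & H^2(A,T(L))\ar[r]\ar[d]^{\alpha^*} & H^2(A,Q)\ar[d]\\
H^1(B,Q)\ar[r]^-{\partial} & H^2(B,I)\ar[r]^-{j} & H^2(B,T(L))\ar[r] & H^2(B,Q)}
\]
the left vertical map is bijective and the right one is injective. The injectivity shows that $\xi=j(c_1)$ for some $c_1\in H^2(A,I)$. Then $j(c-\alpha^*c_1)=0$, so the bijectivity gives $c-\alpha^*c_1=\alpha^*\partial y$ for some $y\in H^1(A,Q)$. The class $c_0=c_1+\partial y$ satisfies $\alpha^*c_0=c$ and $j(c_0)=\xi$. The last equation means that $\phi^*c_0=\xi$ in $H^2(G_K,I)$, which proves the claim.
\end{proof}

\begin{thm}\label{realise}
There is a marked field whose absolute Galois group is generic.
\end{thm}
\begin{proof}
Let $K_0=\Qb(t_\delta\mid\delta\in\Delta)^\Delta$, with the natural surjection $G_{K_0}\to\Delta$ and the zero marking. A countable field has countably many finite extensions. So by Remark \ref{countable} and Proposition \ref{step} we can construct marked fields $K_0\subseteq K_1\subseteq\cdots$ with the following properties. The restriction maps are morphisms, and every marked embedding problem for every $G_{K_i}$ has a solution after composition with $G_{K_n}\to G_{K_i}$ for some $n\geq i$.

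Let $K$ be the union of the $K_n$. Then $G_K$ is the limit of the $G_{K_n}$ and $H^2(G_K,I)$ is the colimit of the groups $H^2(G_{K_n},I)$, so $K$ is a marked field. Every morphism from $G_K$ to a finite marked group factors through some $G_{K_i}$. Hence $G_K$ is generic.
\end{proof}

\section{Surface relations and random relations}\label{sec:relations}

In this section $\Delta=1$ and $I=(\Q/\Z)^m$. A marking of $G$ is then an $m$-tuple of homomorphisms $\iota_{G,j}\colon H^2(G,\Q/\Z)\to\Q/\Z$. Let $X$ be the basis of $F$. Homomorphisms from $F$ to a finite group $H$ correspond to maps $X\to H$ which are trivial outside a finite set. Our convention is $[x,y]=xyx^{-1}y^{-1}$.

\begin{notn}\label{relmarking}
Let $r\in(F')^m$. We mark $G_r$ as follows. A class $c\in H^2(G_r,\Q/\Z)$ is inflated from a central extension $E$ of a finite quotient $A$ of $G_r$ by a finite subgroup of $\Q/\Z$. Lift $F\to A$ to $F\to E$, and let $\iota_{G_r,j}(c)\in\Q/\Z$ be the image of $r_j$. Two lifts agree on $F'$, so the choice of lift does not matter. Up to sign, $\iota_{G_r,j}$ is the inverse of the transgression isomorphism $\Hom(R/[R,F],\Q/\Z)\to H^2(G_r,\Q/\Z)$ followed by evaluation at $r_j$, where $R=\ker(F\to G_r)$. In particular it is a well-defined homomorphism.
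\end{notn}

\begin{defn}
We call $r\in(F')^m$ {\it flexible} if the following holds. Let $H$ be a finite group, let $N\subseteq H$ be a normal subgroup, let $\psi_0\colon F\to H$ be a homomorphism which is surjective modulo $N$, and let $n_1,\ldots,n_m\in[N,H]$. Then there is a surjection $\psi\colon F\to H$, congruent to $\psi_0$ modulo $N$, with $\psi(r_j)=\psi_0(r_j)n_j$ for all $j$.
\end{defn}

\begin{prop}\label{flexible}
If $r$ is flexible, then $G_r$ is generic.
\end{prop}
\begin{proof}
Let $(\phi\colon G_r\to A,\ \alpha\colon B\to A)$ be a marked embedding problem. Choose a Schur cover of $B$, that is, a finite central extension $1\to Z\to H\to B\to1$ such that $f\mapsto f_*[H]$ is an isomorphism $\Hom(Z,\Q/\Z)\to H^2(B,\Q/\Z)$. There are unique $z_j\in Z$ with $\iota_{B,j}(f_*[H])=f(z_j)$ for all $f$. Let $N$ be the kernel of $H\to A$, and lift $F\to G_r\to A$ to $\psi_0\colon F\to H$.

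The group $E=H/[N,H]$ is a central extension of $A$ by $\overline N=N/[N,H]$. Let $f\colon\overline N\to\Q/\Z$ be a character. The class $\alpha^*f_*[E]$ is the push-out of $[H]$ along $Z\to\overline N\to\Q/\Z$. Since $\phi$ and $\alpha$ are morphisms, we get
\[
f(\psi_0(r_j))=\iota_{G_r,j}(\phi^*f_*[E])=\iota_{A,j}(f_*[E])=\iota_{B,j}(\alpha^*f_*[E])=f(z_j).
\]
Hence $z_j\in\psi_0(r_j)[N,H]$. As $r$ is flexible, there is a surjection $\psi\colon F\to H$ over $A$ with $\psi(r_j)=z_j$ for all $j$. Its composite with $H\to B$ kills the $r_j$, so it induces a surjection $G_r\to B$ over $A$. This is a morphism by Notation \ref{relmarking} and the choice of the $z_j$.
\end{proof}

\begin{prop}\label{surface}
Let $m=1$ and $X=\{x_1,y_1,x_2,y_2,\ldots\}$. Then $r=\prod_{i\geq1}[x_i,y_i]$ is flexible.
\end{prop}
\begin{proof}
Let $H$, $N$, $\psi_0$ and $n_1$ be given, and put $z=\psi_0(r)n_1$. Choose $g$ such that $\psi_0$ kills $x_i$ and $y_i$ for $i>g$. We first correct $\psi_0(r)$ modulo $[N,N]$.

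The group $M=N/[N,N]$ is a module over $A=H/N$, and we write it additively. Replace $\psi_0(s)$ by $k_s\psi_0(s)$ with $k_s\in N$, for $s\in\{x_1,y_1,\ldots,x_g,y_g\}$. Modulo $[N,N]$ this multiplies $\psi_0(r)$ on the left by $\sum_s(\partial r/\partial s)k_s$, where the Fox derivatives act through $A$. With $w_i=\prod_{l<i}[x_l,y_l]$ they are
\[
\frac{\partial r}{\partial x_i}=w_i\big(1-x_iy_ix_i^{-1}\big),\qquad
\frac{\partial r}{\partial y_i}=w_i\big(1-x_i(y_ix_i^{-1}y_i^{-1})x_i^{-1}\big)x_i.
\]
Let $\lambda\colon M\to\Q/\Z$ be a character which kills all these sums. We show by induction on $i\leq g$ that $\lambda$ is invariant under $x_i$ and $y_i$. By the induction hypothesis it is invariant under $w_i$. The formulas then show that it is invariant under $x_iy_ix_i^{-1}$ and $x_i(y_ix_i^{-1}y_i^{-1})x_i^{-1}$. These two elements generate the same subgroup as $x_i$ and $y_i$, which completes the induction.

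So $\lambda$ is $A$-invariant, and thus it kills $[N,H]/[N,N]$. It follows that every element of $[N,H]/[N,N]$ is one of the sums above. We obtain a $\psi_1$, congruent to $\psi_0$ modulo $N$ and trivial on $x_i,y_i$ for $i>g$, with $\psi_1(r)^{-1}z\in[N,N]$.

Write $\psi_1(r)^{-1}z=[a_1,b_1]\cdots[a_h,b_h]$ with $a_i,b_i\in N$. Let $\psi$ agree with $\psi_1$ on the first $g$ pairs $(x_i,y_i)$. Send the next $h$ pairs to the $(a_i,b_i)$, the next $|N|$ pairs to $(k,1)$ with $k$ running through $N$, and all remaining pairs to $(1,1)$. Then $\psi$ is surjective, it is congruent to $\psi_0$ modulo $N$, and $\psi(r)=z$.
\end{proof}

\begin{prop}\label{random}
Almost every $r\in(F')^m$ is flexible.
\end{prop}
\begin{proof}
There are countably many data $(H,N,\psi_0,n_1,\ldots,n_m)$ up to isomorphism, so we may fix one. Let $\psi_0$ be trivial outside the finite set $X_0\subset X$. Choose pairwise disjoint subsets $X_1,X_2,\ldots$ of $X\setminus X_0$ with $|N|$ elements each. For $i\geq1$ let $\psi_i\colon F\to H$ agree with $\psi_0$ on $X_0$, map $X_i$ bijectively onto $N$, and kill the rest of $X$. Each $\psi_i$ is surjective and congruent to $\psi_0$ modulo $N$. Since $N/[N,H]$ is central in $H/[N,H]$, the maps $\psi_i$ and $\psi_0$ agree on $F'$ modulo $[N,H]$.

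Consider $\Psi=(\psi_0,\psi_1,\ldots,\psi_k)\colon F\to H^{k+1}$. For $i\geq1$ the image of $\Psi$ contains the copy of $N$ in the $i$-th factor, and it surjects onto that factor. Taking commutators we see that $\Psi(F')$ contains $1\times[N,H]^k$. The elements $\Psi(r_j)$ are independent and uniformly distributed in $\Psi(F')$. Therefore the $km$ elements
\[
\psi_0(r_j)^{-1}\psi_i(r_j),\qquad1\leq i\leq k,\quad1\leq j\leq m,
\]
are independent and uniformly distributed in $[N,H]$. So the probability that none of $\psi_1,\ldots,\psi_k$ has the required values on the $r_j$ is $(1-|[N,H]|^{-m})^k$. This tends to $0$ as $k\to\infty$.
\end{proof}

\section{Proofs of the main theorems and some consequences}\label{sec:proofs}

We will use that the abelianisation of a profinite group $U$ is torsion-free if and only if its Pontryagin dual $H^1(U,\Q/\Z)$ is divisible.

\begin{proof}[Proof of Theorem \ref{main}]
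Existence and uniqueness is Proposition \ref{fraisse}, and the statements on cohomology are part of Theorem \ref{duality}. The implication $(iii)\Rightarrow(i)$ follows from Theorem \ref{realise} and uniqueness. If $L\supseteq\Qb$, then $H^1(G_L,\Q/\Z)\cong L^\times\otimes\Q/\Z$ by Kummer theory, and this group is divisible. Hence $(i)$ implies $(ii)$.

Assume $(ii)$, and let $U\subseteq D(I)$ be the preimage of a subgroup $\Delta'\subseteq\Delta$. For $n\geq1$ and a prime $p$ consider the sequence $0\to\Z/n\to\Z/np\to\Z/p\to0$. Since $H^1(U,\Q/\Z)$ is divisible, the map $H^1(U,\Z/np)\to H^1(U,\Z/p)$ is surjective. So $H^2(U,\Z/n)\to H^2(U,\Z/np)$ is injective. By Theorem \ref{duality}$(a)$ the dual map is multiplication by $p$ from $I^{\Delta'}[np]$ to $I^{\Delta'}[n]$, which is therefore surjective. Thus $I^{\Delta'}$ is divisible, and $(iii)$ holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{presentation}]
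By Propositions \ref{flexible}, \ref{surface} and \ref{random} the groups in question are generic. They are isomorphic to $D_m$ by Proposition \ref{fraisse}. As $(\Q/\Z)^m$ is divisible, $D_m$ is an absolute Galois group by Theorem \ref{main}.
\end{proof}

For Theorem \ref{prop} we need to recover the solvability of embedding problems from the cup product. We keep $\Delta=1$ and $I=(\Q/\Z)^m$, and we view a marking as a homomorphism $\iota_G\colon H^2(G,\Q/\Z)\to(\Q/\Z)^m$. We identify $\F_p$ with the $p$-torsion of $\Q/\Z$.

\begin{prop}\label{ganea}
Let $G$ be a pro-$p$ group satisfying condition $(iii)$ of Theorem \ref{prop}. Then $G$ has a marking for which every marked embedding problem with $B$ a $p$-group has a solution.
\end{prop}
\begin{proof}
Since $H^1(G,\Q/\Z)$ is divisible, $H^2(G,\F_p)$ maps isomorphically onto the $p$-torsion of $H^2(G,\Q/\Z)$. Choose an isomorphism $H^2(G,\F_p)\cong\F_p^m$ and extend it to a homomorphism $\iota_G\colon H^2(G,\Q/\Z)\to(\Q/\Z)^m$.

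Let $(\phi,\alpha)$ be a marked embedding problem with $B$ a $p$-group. Filtering $\ker\alpha$ by normal subgroups of $B$, we may assume that $Z=\ker\alpha$ is central of order $p$. We identify $Z$ with $\F_p$. Let $e\in H^2(A,\F_p)$ be the class of $B$. Then $\alpha^*e=0$, so
\[
\iota_G(\phi^*e)=\iota_A(e)=\iota_B(\alpha^*e)=0.
\]
As $\iota_G$ is injective on $H^2(G,\F_p)$, we get $\phi^*e=0$. Hence $\phi$ lifts to a homomorphism $\psi_0\colon G\to B$. The other lifts are the maps $\psi_\chi=\psi_0\cdot\chi$ for $\chi\in H^1(G,\F_p)$.

We now compare the markings induced by these lifts. Let $c\in H^2(B,\Q/\Z)$. Since $H^2(Z,\Q/\Z)=0$, the K\"unneth formula shows that the pull-back of $c$ along the multiplication $B\times Z\to B$ is
\[
\mathrm{pr}_B^*c+\mathrm{pr}_B^*\theta(c)\cup\mathrm{pr}_Z
\]
for a unique $\theta(c)\in H^1(B,\F_p)$. Let $E$ be the central extension of $B$ by $\Q/\Z$ with class $c$. Up to sign, $\theta(c)$ sends $b$ to the commutator in $E$ of lifts of $b$ and of $1\in Z$. So $\theta(c)$ kills $Z$, and we regard it as an element of $H^1(A,\F_p)$. Pulling back along $(\psi_0,\chi)\colon G\to B\times Z$ gives
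\[
\psi_\chi^*c=\psi_0^*c+\phi^*\theta(c)\cup\chi.
\]
If $\theta(c)=0$, then the preimage of $Z$ in $E$ is central. It splits over $Z$ because $\Q/\Z$ is divisible. Dividing $E$ by a complement shows that $c$ is inflated from $A$.

The homomorphism $\iota_B-\iota_G\circ\psi_0^*$ vanishes on the classes inflated from $A$, hence on $\ker\theta$. So it equals $\delta\circ\theta$ for a linear map $\delta\colon\mathrm{im}\,\theta\to\F_p^m$. The map $\phi^*$ is injective on $H^1(A,\F_p)$. Applying $(*)$ to a basis of $\phi^*(\mathrm{im}\,\theta)$, we find a $\chi$ with $\iota_G(\phi^*a\cup\chi)=\delta(a)$ for all $a\in\mathrm{im}\,\theta$. For such a $\chi$ we have $\iota_G\circ\psi_\chi^*=\iota_B$.

These $\chi$ form a coset of a subspace of finite codimension in $H^1(G,\F_p)$, so there are infinitely many of them. A lift of $\phi$ which is not surjective is the composite of $\phi$ with a section of $\alpha$, so there are only finitely many such lifts. Hence some $\psi_\chi$ is a solution.
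\end{proof}

\begin{proof}[Proof of Theorem \ref{prop}]
A pro-$p$ group satisfying $(iii)$ has countably many open subgroups. By Proposition \ref{ganea}, the uniqueness argument in Proposition \ref{fraisse} applies to any two such groups and shows that they are isomorphic. So it suffices to prove that the groups in $(i)$ and $(ii)$ satisfy $(iii)$.

Let $U\subseteq D_m$ be open. By Theorem \ref{duality}$(a)$ the components $\iota_{U,1},\ldots,\iota_{U,m}$ of $\iota_U$ identify $H^2(U,\F_p)$ with $\F_p^m$. By Corollary \ref{subgroups} the countable group $H^1(U,\F_p)$ is infinite. We claim that $U$ satisfies $(*)$. If not, there are linearly independent $a_1,\ldots,a_n$ and a non-zero matrix $(\lambda_{ij})$ over $\F_p$ with
\[
\sum_{i,j}\lambda_{ij}\,\iota_{U,j}(a_i\cup x)=0\quad\text{for all }x\in H^1(U,\F_p).
\]
Then $\big(\sum_i\lambda_{ij}a_i\big)_j$ is a non-zero element of $H^1(U,\F_p)^m=H^1(U,\Hom(\F_p,I))$ which contradicts Theorem \ref{duality}$(b)$.

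Let $S$ be a Sylow $p$-subgroup of $D_m$. Its mod $p$ cohomology is the colimit of that of the open subgroups $U\supseteq S$. The transition maps are injective, since the indices are prime to $p$. In degree two they are therefore isomorphisms. So $S$ inherits $(*)$ and the conditions on the dimensions. By Theorem \ref{main} the group $S$ is the absolute Galois group of a field containing $\Qb$, so $H^1(S,\Q/\Z)$ is divisible. This proves that $(ii)$ implies $(iii)$, and it also gives the last sentence of the theorem.

Let $P$ be the maximal pro-$p$ quotient of $D_m$. Then $H^1(P,\Q/\Z)$ is the $p$-primary part of $H^1(D_m,\Q/\Z)$, so it is divisible. The inflation from $P$ to $D_m$ is bijective on $H^1(-,\F_p)$ and injective on $H^2(-,\F_p)$. It is also surjective on $H^2(-,\F_p)$, because by $(*)$ every class is a cup product. Hence $P$ satisfies $(iii)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{new}]
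Let $S$ be a Sylow $p$-subgroup of $D_m$. It is an absolute Galois group, and it has $\dim H^2(S,\F_p)=m$ relations. Part $(i)$ follows from Corollary \ref{subgroups}, because pro-$p$ groups of cohomological dimension at most one are free.

Suppose that $S$ is the free pro-$p$ product of non-trivial groups $S_1$ and $S_2$. Then $H^i(S,\F_p)=H^i(S_1,\F_p)\oplus H^i(S_2,\F_p)$ for $i=1,2$, compatibly with cup products. For a non-zero $a\in H^1(S_1,\F_p)$ we have $a\cup H^1(S,\F_p)\subseteq H^2(S_1,\F_p)$. So $(*)$ forces $H^2(S_2,\F_p)=0$. By symmetry $H^2(S_1,\F_p)=0$, which contradicts $m\geq2$. This proves $(ii)$.

The group $S$ is torsion-free, since $\cd(S)\leq2$. A semidirect product as in $(iii)$ would therefore contain a subgroup $\Z_p\rtimes\Z_p$. This subgroup has two generators and is not free, which contradicts $(i)$.
\end{proof}

\begin{rem}
The quotient map from $F$ to the free pro-$p$ group of countably infinite rank is surjective on commutator subgroups, so it preserves their Haar measures. Hence Theorems \ref{presentation} and \ref{prop} also give a pro-$p$ statement. The quotient of this free pro-$p$ group by $m$ random elements of its commutator subgroup is almost surely the absolute Galois group of Theorem \ref{prop}.
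\end{rem}

\end{document}
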